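# Convergence and divergence of quasi-Newton matrices, and the exact order of BFGS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Whether the matrices generated by Broyden's method converge is a long-standing open question. We settle it. Under the standard local hypotheses they always converge in dimension $n\le2$. In every dimension $n\ge3$ they can diverge, even for the gradient of a smooth strongly convex function with an exact initial Jacobian. For the symmetric updates (PSB, BFGS, DFP and the convex Broyden class), we show that the matrix corrections, sorted by size, decay geometrically. In particular, the PSB matrices converge at a nondegenerate minimizer with no independence assumption on the steps. It also follows that classical BFGS converges at the rate $e^{-ck^2/n}$, and we show that this is optimal up to the constant $c$. The positive results build on the Frobenius-norm potential used by Jin and Mokhtari, which we extend to a potential that acts at every scale.

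## 1. Problem and results

Let $F:\mathbb R^n\to\mathbb R^n$ be $C^1$ near a root, which we place at $0$. Assume that $A=F'(0)$ is invertible and that $\|F'(x)-A\|\le L\|x\|$ near $0$. Unmarked norms are Euclidean or spectral. A quasi-Newton method computes

$$F_k=F(x_k),\qquad s_k=-B_k^{-1}F_k,\qquad x_{k+1}=x_k+s_k,\qquad y_k=F_{k+1}-F_k,$$

and updates $B_k$. With $r=y-Bs$, the classical updates are:

- **Broyden:** $B_+=B+\dfrac{rs^T}{s^Ts}$.
- **Powell-symmetric-Broyden (PSB):** $B_+=B+\dfrac{rs^T+sr^T}{s^Ts}-\dfrac{(r^Ts)\,ss^T}{(s^Ts)^2}$.
- **Convex class:** $B_+=tB^{\rm BFGS}+(1-t)B^{\rm DFP}$ with $t=t_k\in[0,1]$, where

$$B^{\rm BFGS}=B-\frac{Bss^TB}{s^TBs}+\frac{yy^T}{y^Ts},\qquad B^{\rm DFP}=\Big(I-\frac{ys^T}{y^Ts}\Big)B\Big(I-\frac{sy^T}{y^Ts}\Big)+\frac{yy^T}{y^Ts}.$$

For PSB and the convex class we assume $F=\nabla f$, $A\succ0$ and $B_0=B_0^T$. For the convex class we also assume $B_0\succ0$ and $y_k^Ts_k>0$, so every $B_k$ is positive definite.

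Call an infinite run **regular** if all $B_k$ are invertible, all $F_k\ne0$, and $\sum_k\|x_k\|<\infty$. Every nonterminating run started sufficiently near $(0,A)$ is regular [1, 2]. Write $\Delta_k=\|B_{k+1}-B_k\|$, and let $\Delta_j^*$ be the $j$-th largest of these numbers.

### Best previous results

**Convergence of the matrices.** The Frobenius-norm argument of Broyden, Dennis and Moré [1] gives $\sum\Delta_k^2<\infty$. This does not decide whether $B_k$ converges.

For Broyden's method, Mannel [3] describes convergence as a long-standing open question and traces it through four surveys, beginning with Dennis and Moré [4]. Convergence is known for uniformly linearly independent steps [5], for systems with $n-1$ exactly modelled linear equations [6], and for a class of singular problems [3].

For PSB, Powell [7] proved convergence under uniform linear independence. Without that assumption, convergence was proved for BFGS and DFP by Ge and Powell [8], and for the restricted Broyden class by Stoer [9]; see also [10].

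**Convergence of the iterates.** Rodomanov and Nesterov [11] raised the question of whether classical quasi-Newton methods converge like $c^{k^2}$, $c^{k^3}$, $k^{-k}$, or otherwise. The best general bounds I know for unit-step BFGS and DFP have the form $(C/k)^{k/2}$. They are due to Rodomanov and Nesterov [12, 13] and Jin and Mokhtari [2]. Exponents quadratic in $k$ have been proved for modified methods that update along greedy or random directions [11, 14].

### New results

**Theorem 1 (Broyden's method).**

(a) If $n\le2$, the matrices $B_k$ converge on every regular run.

(b) Let $n\ge3$ and $\varepsilon>0$. There are $f\in C^\infty(\mathbb R^n)$ and $x_0$ such that

$$\nabla f(0)=0,\qquad \sup_x\|\nabla^2f(x)-I\|\le\varepsilon,\qquad \|x_0\|\le\varepsilon,\qquad \nabla^2f(x_0)=\nabla^2f(0)=I,$$

and the following holds. Broyden's method for $F=\nabla f$ with $B_0=I$ generates a regular, Q-superlinearly convergent run, and the cluster points of $(B_k)$ form a circle of positive radius. Moreover, $\sum\Delta_k^p=\infty$ for every $0<p<2$.

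**Theorem 2 (symmetric updates).** Let $n\ge2$. Let $\kappa$ be the condition number of $A$ for PSB, and let $\kappa=1$ for the convex class. On every regular run,

$$\limsup_{j\to\infty}(\Delta_j^*)^{1/j}\le\Gamma,\qquad \limsup_{k\to\infty}\|x_k\|^{2/k^2}\le\Gamma,\qquad\text{where } \Gamma=\Big(\frac{\kappa}{\kappa+1}\Big)^{1/(n-1)}.$$

In particular, $\sum\Delta_k^p<\infty$ for every $p>0$, and $B_k$ converges.

**Theorem 3 (sharpness).** For every $n\ge2$ there is $\gamma\in[1-1/n,1)$ with the following property. For PSB, and for the convex class with any prescribed sequence $(t_k)$, there are regular runs on $f(x)=\frac12\|x\|^2$, with $B_0$ arbitrarily close to $I$, such that

$$\lim_k\Delta_k^{1/k}=\lim_k\|x_k\|^{2/k^2}=\gamma .$$

Thus, for unit-step BFGS and DFP,

$$1-\frac1n\ \le\ \sup_{\text{regular runs}}\ \limsup_k\|x_k\|^{2/k^2}\ \le\ 2^{-1/(n-1)}.$$

The bounds coincide for $n=2$. For every $n$, their logarithms differ by a factor of at most $1/\ln2$. So the answer to the question in [11] is $c^{k^2}$, and the worst-case R-order is one. Section 5 also gives a non-asymptotic bound.

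### Method

Jin and Mokhtari [2] treat the Frobenius norm of the Hessian error as a budget. Each step uses up the square of the error in the step direction, and summing these costs gives a rate. For Broyden's method we use a matrix-valued form of this budget, and we show that the square-summability it yields is the best possible.

For symmetric updates we replace $\|E\|_F^2$ by

$$\Phi_\mu(E)=\tfrac12\ln\det(I+E^2/\mu^2),\qquad\mu>0.$$

The Frobenius potential is the limit of $2\mu^2\Phi_\mu$ as $\mu\to\infty$. For small $\mu$ the budget is only $O(n\ln(1/\mu))$, yet an error much larger than $\mu$ costs a constant amount within two steps. This potential differs from the trace–determinant potential of Byrd and Nocedal [15], which takes the determinant of $B$ rather than of its error.

## 2. Common identities

We normalize as follows:

- For Broyden's method, multiply $F$ and $B_k$ on the left by $A^{-1}$, so that $A=I$.
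- For the convex class, change variables by $A^{1/2}$, so that $A=I$.
- For PSB, multiply $f$ and $B_k$ by a scalar, so that $I\preceq A\preceq\kappa I$.

The methods are invariant under these changes. Neither these changes nor discarding finitely many steps affects the conclusions of Theorems 1(a) and 2.

Put

$$E_k=B_k-A,\quad u_k=\frac{s_k}{\|s_k\|},\quad P_k=I-u_ku_k^T,\quad q_k=E_ku_k,\quad \eta_k=\frac{y_k}{\|s_k\|}-Au_k,$$

and $\rho_k=\|q_k\|$, $\epsilon_k=\|\eta_k\|$. For large $k$ we have $\epsilon_k\le L\max(\|x_k\|,\|x_{k+1}\|)$, so $\sum\epsilon_k<\infty$. By definition,

$$F_k=-\|s_k\|(Au_k+q_k),\qquad F_{k+1}=-\|s_k\|(q_k-\eta_k).\tag{1}$$

Consequently,

$$Au_{k+1}+q_{k+1}\ \text{ is a positive multiple of }\ q_k-\eta_k.\tag{2}$$

Near $0$, $\|F(x)\|$ is comparable to $\|x\|$. So if $\rho_k\to0$, then (1) gives

$$\|x_{k+1}\|\le C(\rho_k+\epsilon_k)\|x_k\|\quad\text{for large }k.\tag{3}$$

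In that case convergence is Q-superlinear, and $\epsilon_k^{1/k}\to0$.

## 3. Broyden's method

### 3.1 Proof of Theorem 1(a)

The update reads $E_{k+1}=E_kP_k+\eta_ku_k^T$. Hence $\Delta_k\le\rho_k+\epsilon_k$, and

$$E_{k+1}E_{k+1}^T=E_kE_k^T-q_kq_k^T+\eta_k\eta_k^T.\tag{4}$$

Taking traces gives $\sum\rho_k^2\le\|E_0\|_F^2+\sum\epsilon_k^2<\infty$. So, in any dimension, (3) holds and $E_kE_k^T$ converges to a matrix $\Sigma$. This limit is singular, because $E_ku_{k-1}=\eta_{k-1}\to0$.

If $\Sigma=0$, then $E_k\to0$. Otherwise $n=2$ and $\Sigma=c^2aa^T$ with $c>0$ and $\|a\|=1$. Call $k\ge1$ *active* if $\rho_k^2>\epsilon_{k-1}+\epsilon_k$. Since $\epsilon_k^{1/k}\to0$, the sum of $\Delta_k$ over inactive $k$ is finite. We may therefore assume that there are infinitely many active indices.

Let $w_k$ be a unit vector perpendicular to $u_{k-1}$. Then $(E_kw_k)(E_kw_k)^T\to\Sigma$. For active $k$,

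$$\|q_k-\eta_k-(w_k^Tu_k)E_kw_k\|\le\epsilon_{k-1}+\epsilon_k<\rho_k^2,\qquad \|q_k-\eta_k\|\ge\rho_k-\rho_k^2.$$

Thus, along active indices, the line spanned by $q_k-\eta_k$ tends to $\mathbb Ra$. By (2) and $q_{k+1}\to0$, so does the line spanned by $u_{k+1}$. Since $E_{k+1}u_{k+1}\to0$, we get $E_{k+1}a\to0$ along these indices.

The conditions $EE^T=\Sigma$ and $Ea=0$ define the two-point set $Z=\{\pm c\,aa_\perp^T\}$, where $a_\perp$ is a unit vector perpendicular to $a$. So $\operatorname{dist}(E_{k+1},Z)\to0$ along active indices. Because the inactive corrections are summable, $\operatorname{dist}(E_k,Z)\to0$ along all indices. Finally $\Delta_k\to0$, so $E_k$ converges to one point of $Z$. ∎

### 3.2 Proof of Theorem 1(b)

We first construct residuals and matrices, and then realize them by adding disjoint bumps to a quadratic. Xu and Hu [16] use this general scheme for a different question, about BFGS with exact line search. Here the error will essentially be a nilpotent matrix $e_1v^T$. We rotate $v$ by angles $\theta_j$, at a cost of only $O(\theta_j^2)$ in the Frobenius budget.

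**Moves.** Fix $0<\delta\le1/20$. Start with $B_0=I$ and $F_0=\delta e_2$. Write $r_k=\|F_k\|$ and $E_k=B_k-I$. Broyden's recurrences are

$$s_k=-B_k^{-1}F_k,\qquad B_{k+1}=B_k+F_{k+1}s_k^T/\|s_k\|^2.$$

We choose $F_{k+1}$ by one of two moves.

- If $E_ks_k\ne0$, make a *linear move*: $F_{k+1}=F_k+s_k=-E_ks_k$. Then $E_{k+1}=E_kP_k$.
- If $E_ks_k=0$, so that $s_k=-F_k$, make a *kick*: choose any $F_{k+1}$ with $0<r_{k+1}\le\delta r_k^{k+2}$.

A linear move does not increase $\|E_k\|_F$, and a kick increases it by at most $\delta r_k^{k+1}$. By induction,

$$\|E_k\|_F\le2\delta\le1/10,\qquad 0<r_{k+1}\le r_k/9.\tag{5}$$

In particular, every $B_k$ is invertible. Since $B_{k+1}B_k^{-1}F_{k+1}$ is a multiple of $F_{k+1}$,

$$s_{k+1}\parallel B_k^{-1}F_{k+1}.\tag{6}$$

Let $V=\operatorname{span}(e_2,e_3)$. Call a state *ready with vector $v$* if $0\ne v\in V$, $E_k=e_1v^T$ and $s_k\parallel e_1$. An initial kick along $e_1$ produces a ready state.

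**Lemma 4.** Consider a ready state with vector $v$, and let $\theta\in(0,\pi/2)$ and $\omega\in(0,1)$. Let $\bar v$ be $\cos\theta$ times the rotation of $v$ by $\theta$ in $V$. In at most five moves we can reach a ready state with vector $v'$ such that:

1. $\|v'-\bar v\|\le\omega\|\bar v\|$;
2. all matrices along the way are within $2\|v\|\sin\theta$ of the first;
3. one correction has norm at least $\frac12\|v\|\sin\theta$.

*Proof.* Number the states locally from $0$. The allowed kick sizes still refer to the global index, and both kicks below can be made arbitrarily small.

Write $v=\bar v+\|v\|\sin\theta\,e$, where $e\in V$ is a unit vector perpendicular to $\bar v$. Let $W=\operatorname{span}(e_1,e)$. For small $\alpha>0$, put

$$u=\alpha e_1+\sqrt{1-\alpha^2}\,e,\qquad \beta=v^Tu,\qquad \zeta=\frac{\alpha\beta}{\beta-\alpha-\alpha^2\beta}.$$

As $\alpha\downarrow0$, we have $\beta\to\|v\|\sin\theta>0$ and $\zeta\to0^+$.

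*Move 1.* If $s_0=\sigma e_1$, kick with $F_1=\sigma\zeta B_0u$. Then $s_1\parallel u$ by (6), and

$$B_1=B_0(I+\zeta ue_1^T),\qquad E_1=e_1v^T+\zeta(u+\beta e_1)e_1^T.$$

The vectors $E_1e=\|v\|\sin\theta\,e_1$ and $E_1e_1=\zeta(u+\beta e_1)$ form a basis of $W$. So $E_1$ maps $W$ bijectively onto itself.

*Move 2.* Since $E_1u\ne0$, this move is linear. By (6), $s_2$ is parallel to $B_1^{-1}E_1u$. Using $B_0^{-1}=I-e_1v^T$ and the definition of $\zeta$, we find

$$B_1^{-1}E_1u=u-B_1^{-1}u=\beta e_1-\frac{\zeta(\beta-\alpha)}{1+\zeta\alpha}\,u=\beta(e_1-\alpha u).$$

Hence $s_1,s_2$ are an orthogonal basis of $W$.

*Move 3.* Since $E_2s_2=E_1s_2\ne0$, this move is also linear. The product $P_1P_2$ is the projection onto $W^\perp$, so $E_3=e_1\bar v^T$. Moreover $F_3\in W$, and $B_3$ is the identity on $W$. Thus $s_3\in W$ and $E_3s_3=0$.

*Move 4.* Kick along $e_1$. Then $s_4\parallel e_1$ and $E_4=e_1\tilde v^T$, where $\tilde v-\bar v\in W$ is as small as we wish. If $\tilde v\perp e_1$, the state is ready.

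*Move 5.* Otherwise a linear move replaces $\tilde v$ by its projection onto $V$ and keeps the step parallel to $e_1$. The state is now ready.

As the kicks tend to zero, $E_1\to E_0$, and all later matrices tend to $e_1\bar v^T$. Since $\|E_0-e_1\bar v^T\|=\|v\|\sin\theta$, all three claims follow. ∎

**Divergence.** Apply the lemma repeatedly with $\theta_j=1/(\sqrt j\ln j)$ and $\omega=2^{-j}$, for $j=3,4,\dots$. Identifying $V$ with $\mathbb C$, the ready vectors satisfy

$$v_{j+1}=v_j\cos\theta_j\,e^{\mathrm i\theta_j}(1+\omega_j),\qquad|\omega_j|\le2^{-j}.$$

Since $\sum\theta_j^2<\infty$, the moduli $|v_j|$ tend to some $R>0$. Since $\sum\theta_j=\infty$, the arguments tend to infinity, with increments tending to zero. By claim 2, the cluster set of $(B_k)$ is therefore

$$\{I+e_1v^T:\ v\in V,\ \|v\|=R\}.$$

For $p<2$ we have $\sum\theta_j^p=\infty$, so claim 3 gives $\sum\Delta_k^p=\infty$.

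**Realization.** Let $\mathcal K$ be the set of indices at which kicks occur. Define

$$c_k=\sum_{l\in\mathcal K,\ l\ge k}F_{l+1},\qquad x_k=F_k+c_k.$$

For a linear move, $x_{k+1}-x_k=F_{k+1}-F_k=s_k$. For a kick, $x_{k+1}-x_k=-F_k=s_k$.

By (5), $\|c_k\|\le2\delta r_k^{k+2}\le r_k/10$. Hence the closed ball of radius $r_k/4$ about $x_k$ lies in the annulus $r_k/2<\|x\|<3r_k/2$. These annuli are disjoint.

Fix a smooth function $\chi$ that equals $1$ near $0$ and is supported in the ball of radius $1/4$. Set

$$f(x)=\tfrac12\|x\|^2-\sum_k\chi\Big(\frac{x-x_k}{r_k}\Big)\,c_k^T(x-x_k).$$

The $m$-th derivative of the $k$-th summand is bounded by $C_m\delta r_k^{k+3-m}$, where $C_m$ depends only on $m$ and $\chi$. So the series converges in every $C^m$ norm, and all derivatives of its sum vanish at $0$. Also $\|\nabla^2f-I\|\le C_2\delta$ everywhere.

Finally, $\nabla f(x_k)=x_k-c_k=F_k$ and $\nabla^2f(x_k)=I$. The constructed sequence is thus a regular run of Broyden's method for $\nabla f$. It converges Q-superlinearly by §3.1. Taking $\delta$ small completes the proof. ∎

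## 4. The multiscale potential

For a symmetric matrix $E$, a unit vector $u$ and $t\in[0,1]$, put

$$P=I-uu^T,\qquad \alpha=u^TEu,\qquad b=PEu,\qquad T_t(E,u)=PEP-\frac{t\,bb^T}{1+\alpha}.$$

Call $(E,u,t)$ *admissible* if $t=0$ or $I+E\succ0$. When $t=0$, all terms multiplied by $t$ are omitted. Note that $T_t(E,u)u=0$.

Set $t_k=0$ for PSB, and discard initial steps so that all $\epsilon_k\le1/4$. Every symmetric update then has the form

$$E_{k+1}=T_{t_k}(E_k,u_k)+D_k,\qquad \|D_k\|_F\le C_0\epsilon_k(1+\|E_k\|),\tag{7}$$

with an absolute constant $C_0$. For PSB, $D=\eta u^T+u\eta^T-(\eta^Tu)uu^T$. For the convex class, rescale $(s,y)$ to $(u,u+\eta)$. The update with $\eta=0$ is $I+T_t(E,u)$, and both $yu^T/y^Tu$ and $yy^T/y^Tu$ are within $O(\|\eta\|)$ of $uu^T$ in Frobenius norm.

Define the one-step factor

$$G_\mu(E,u,t)=\exp\big(\Phi_\mu(T_t(E,u))-\Phi_\mu(E)\big).$$

**Lemma 5.** Let $(E,u,t)$ be admissible. Let $\lambda_i$ be the eigenvalues of $E$, and let $\pi_i$ be the squared coordinates of $u$ in a corresponding orthonormal eigenbasis. The weights

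$$\nu_i=\pi_i\Big(1-t+t\,\frac{1+\lambda_i}{1+\alpha}\Big)$$

are nonnegative and sum to one, and

$$G_\mu(E,u,t)\le\sum_i\nu_i\,(1+\lambda_i^2/\mu^2)^{-1/2}\le1.\tag{8}$$

*Proof.* The claim about the weights follows from admissibility and $\sum\pi_i\lambda_i=\alpha$.

Let $C$ be the compression of $E$ to $u^\perp$. For nonreal $z$, let $m=u^T(E-z)^{-1}u$. Cramer's rule and the Schur complement give

$$m=\frac{\det(C-z)}{\det(E-z)},\qquad \frac1m=\alpha-z-b^T(C-z)^{-1}b.\tag{9}$$

Write $T=T_t(E,u)$. By the matrix determinant lemma,

$$\begin{aligned}\frac{\det(T-z)}{\det(E-z)}&=-zm\Big(1-\frac{t}{1+\alpha}\Big(\alpha-z-\frac1m\Big)\Big)\\&=-z\Big((1-t)m+t\,\frac{1+(1+z)m}{1+\alpha}\Big)=\sum_i\nu_i\frac{-z}{\lambda_i-z}.\end{aligned}$$

At $z=\mathrm i\mu$ the left side has modulus $G_\mu(E,u,t)$. The triangle inequality gives (8). ∎

Take logarithms in (8), multiply by $2\mu^2$ and let $\mu\to\infty$. This gives

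$$\|T_t(E,u)\|_F^2\le\|E\|_F^2-\sum_i\nu_i\lambda_i^2,\tag{10}$$

which is the Frobenius inequality underlying [2].

**Lemma 6.** On a regular run of a symmetric method, $\sup_k\|E_k\|_F<\infty$ and $\sum\rho_k^2<\infty$. Moreover, (3) holds, and $\Delta_k\le C(\rho_k+\epsilon_k)$ for large $k$.

*Proof.* By (7) and (10),

$$1+\|E_{k+1}\|_F\le(1+C_0\epsilon_k)(1+\|E_k\|_F).$$

So $(E_k)$ is bounded.

For the convex class, $(B_k^{-1})$ is bounded too. To see this, note that $B^{\rm DFP}-B^{\rm BFGS}$ is positive semidefinite of rank at most one. By the Sherman–Morrison formula, $B_{k+1}^{-1}$ is a convex combination of their inverses. These inverses are the BFGS and DFP updates of $B_k^{-1}$ with $s$ and $y$ exchanged. The preceding argument therefore applies to $B_k^{-1}-I$, with $2\epsilon_k$ in place of $\epsilon_k$.

In all cases, then, $\nu_i\ge c\pi_i$ for some $c>0$ independent of $k$. Equations (7) and (10) give

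$$\|E_{k+1}\|_F^2\le\|E_k\|_F^2-c\rho_k^2+C\epsilon_k.$$

Summing gives $\sum\rho_k^2<\infty$, and hence (3). The bound on $\Delta_k$ follows from (7), since $|\alpha|,\|b\|\le\rho_k\to0$. ∎

A single step may barely decrease $\Phi_\mu$. This happens when $u$ lies almost entirely in the eigenspaces of small eigenvalues. The next lemma shows that the following step then compensates.

**Lemma 7 (two steps).** Let $I\preceq A\preceq\kappa I$ and $\kappa/(\kappa+1)<\beta<1$. There is $h=h(\kappa,\beta)\in(0,1/2)$ with the following property.

Let $(E,u,t)$ and $(E',u',t')$ be admissible, let $\mu>0$, and put $q=Eu$, $q'=E'u'$. Suppose that

- $E'=T_t(E,u)+D$ with $\|D\|\le\mu$;
- $Au'+q'$ is a positive multiple of $q-\eta$, with $\|\eta\|\le\mu$;
- $\|q\|,\|q'\|\le h$ and $\mu\le h^2\|q\|$.

Then $G_\mu(E,u,t)\,G_\mu(E',u',t')\le\beta^2$.

*Proof.* Call the two factors $G$ and $G'$. Throughout, $h$ is small and the constants in $O(\cdot)$ are absolute. Put $\rho=\|q\|$ and $\sigma=\mu/h\le h\rho$.

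Let $S$ and $S'$ be the spectral subspaces of $E$ and $E'$ for eigenvalues in $[-\sigma,\sigma]$, with orthogonal projections $\Pi$ and $\Pi'$. Define $\theta,\theta'\in[0,\pi/2]$ by $\cos\theta=\|\Pi u\|$ and $\cos\theta'=\|\Pi'u'\|$.

In (8), the terms with $|\lambda_i|>\sigma$ contribute at most $h$ in total. For the other terms, $\nu_i\le\pi_i(1+h)/(1-h)$. Therefore

$$G\le\cos^2\theta+O(h),\qquad G'\le\cos^2\theta'+O(h).\tag{11}$$

If $\cos^2\theta\le1/4$, we are done for small $h$, because $G'\le1$ and $\beta>1/2$. Assume from now on that $\cos^2\theta>1/4$.

Let $w=u-\Pi u$. Then $\|w\|=\sin\theta$, $Pw=w-\sin^2\theta\,u$ and $\|Ew-q\|\le\sigma$. So $PEPw=\cos^2\theta\,b+O(h\rho)$. Also $\|b\|^2/(1+\alpha)\le2h\rho$ and $\|D\|\le h\rho$. Hence

$$E'w=\cos^2\theta\,b+O(h\rho).$$

But $\|\Pi'E'w\|\le\sigma\le h\rho$. It follows that $\|\Pi'b\|=O(h\rho)$.

Next, $q=\alpha u+b$, and

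$$|\alpha|\le|w^Tq|+|(\Pi u)^TEu|\le\rho\sin\theta+\sigma.$$

Thus $\|\Pi'q\|/\rho\le\sin\theta+O(h)$.

Let $z=Au'/\|Au'\|$. Since $\|Au'\|\ge1$, $\|q'\|\le h$ and $\|\eta\|\le h\rho$, the second hypothesis gives $\|z-q/\rho\|=O(h)$. So $\|\Pi'z\|\le\sin\theta+O(h)$. Because $\sin\theta<\sqrt3/2$, the angle between $z$ and $S'$ is at least $\pi/2-\theta-O(h)$. (The angle to $\{0\}$ is taken to be $\pi/2$.)

Kantorovich's inequality states that $u'^Tz\ge2\sqrt\kappa/(1+\kappa)$. Equivalently, the angle between $u'$ and $z$ is at most $\psi=\arcsin\frac{\kappa-1}{\kappa+1}$. The triangle inequality for angles gives $\theta+\theta'\ge\pi/2-\psi-O(h)$. Hence

$$\cos\theta\cos\theta'\le\frac{1+\cos(\theta+\theta')}2\le\frac{1+\sin\psi}2+O(h)=\frac\kappa{\kappa+1}+O(h).$$

Together with (11), this proves the lemma for small $h$. ∎

## 5. Proof of Theorem 2

Fix $\beta$ and $h$ as in Lemma 7. Put

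$$\delta_k=\max(\rho_k,\epsilon_k),\qquad K=\sup_k\|E_k\|,\qquad J=\#\{k:\rho_k>h\}\le h^{-2}\sum_k\rho_k^2.$$

Each $\delta_k$ is positive, by (1). For $\tau\in(0,1)$ we bound $N(\tau)=\#\{k:\delta_k>\tau\}$.

Set $\mu=h^2\tau$. Let $k_0\ge1$ be the least index such that

$$\sum_{k\ge k_0-1}(\epsilon_k+\|D_k\|)\le\mu.$$

By (7), $\|E_{k_0}u_{k_0-1}\|\le\mu$. So $E_{k_0}$ has an eigenvalue of modulus at most $\mu$, and

$$\Phi_\mu(E_{k_0})\le(n-1)\ln(1+K/\mu)+\tfrac12.$$

The function $\lambda\mapsto\frac12\ln(1+\lambda^2/\mu^2)$ is $1/(2\mu)$-Lipschitz. With $G_k=G_\mu(E_k,u_k,t_k)$, Weyl's eigenvalue inequality gives

$$\Phi_\mu(E_{k+1})\le\Phi_\mu(E_k)+\ln G_k+\frac{n\|D_k\|}{2\mu}.$$

Since $\Phi_\mu\ge0$, summing yields

$$\sum_{k\ge k_0}\ln(1/G_k)\le(n-1)\ln(1+K/\mu)+n.\tag{12}$$

Every term on the left is nonnegative, by Lemma 5.

If $k\ge k_0$ and $\delta_k>\tau$, then $\rho_k>\tau$. For all but at most $2J$ such indices we also have $\rho_k,\rho_{k+1}\le h$. For these indices, (2), (7) and Lemma 7 give

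$$\ln(1/G_k)+\ln(1/G_{k+1})\ge2\ln(1/\beta).$$

Each term of (12) occurs in at most two of these inequalities. Therefore

$$N(\tau)\le k_0+2J+\frac{(n-1)\ln\big(1+K/(h^2\tau)\big)+n}{\ln(1/\beta)}.\tag{13}$$

Since $\epsilon_k^{1/k}\to0$, we have $k_0=o(\ln(1/\tau))$ as $\tau\to0$. Let $\delta_j^*$ be the $j$-th largest $\delta_k$. Then $N(\delta_j^*/2)\ge j$, so (13) gives

$$\limsup_j(\delta_j^*)^{1/j}\le\beta^{1/(n-1)}.$$

Letting $\beta\downarrow\kappa/(\kappa+1)$, we obtain $\ln\delta_j^*\le j\ln\Gamma+o(j)$.

By Lemma 6, after discarding initial steps, $\Delta_k\le C\delta_k$ and $\|x_{k+1}\|\le C\delta_k\|x_k\|$ for all $k$. The first inequality proves the claim about $\Delta_j^*$. The second gives

$$\ln\|x_k\|\le O(k)+\sum_{j=1}^k\ln\delta_j^*\le\tfrac12k^2\ln\Gamma+o(k^2).\qquad∎$$

The same count gives a uniform bound under the hypotheses of Jin and Mokhtari.

**Corollary 8.** There is an absolute constant $c>0$ with the following property. Let $f$ be $m$-strongly convex with Lipschitz gradient and minimizer $0$. Suppose that $\|\nabla^2f(x)-A\|\le L\|x\|$ for all $x$, and that

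$$Lm^{-3/2}\|A^{1/2}x_0\|\le\tfrac1{120},\qquad\|A^{-1/2}B_0A^{-1/2}-I\|_F\le\tfrac17.$$

Then every nonterminating run of the convex class satisfies

$$\|A^{1/2}x_k\|\le e^{-ck^2/n}\,\|A^{1/2}x_0\|\qquad\text{for all }k\ge0.$$

*Proof.* Normalize so that $A=I$. The results of [2, §§3.3 and 4.2], with parameters $(\epsilon,\delta,\rho)=(1/120,1/7,1/2)$, give

$$\|x_{k+1}\|\le\tfrac12\|x_k\|,\qquad\|E_k\|_F\le\tfrac27,\qquad\epsilon_k\le\tfrac{2^{-k}}{120},\qquad\|F_k-x_k\|\le\tfrac1{240}\|x_k\|.$$

So no steps need to be discarded, and all constants in (3) and Lemma 6 are absolute.

Take $\beta=3/4$. Then $K$, $J$ and $1/h$ are bounded by absolute constants, and $k_0\le C\ln(2/\tau)$. By (13), $N(\tau)\le Cn\ln(2/\tau)$.

The ratios $\omega_k=\|x_{k+1}\|/\|x_k\|$ satisfy $\omega_k\le\min(1/2,C\delta_k)$. Hence the $j$-th largest ratio obeys $j\le C'n\ln(1/\omega_j^*)$, with $C'$ absolute. Multiplying the $k$ largest ratios proves the claim with $c=1/(2C')$. ∎

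This improves the bound $k^{-k/2}$ of [2] once $k$ exceeds a constant multiple of $n\ln n$.

## 6. Proof of Theorem 3

For small errors on $f=\frac12\|x\|^2$, the iteration is approximately $(E,u)\mapsto(PEP,\,Eu/\|Eu\|)$. We construct a self-similar orbit of this map and then correct it to an exact run. For an earlier analysis of unit-step BFGS and DFP on two-dimensional quadratics, see Powell [17].

### Step 1: a polynomial identity

Put $m=n-1$. We find $\gamma\in[1-1/n,1)$ and positive numbers $\lambda_1,\dots,\lambda_m$ with $\lambda_i<\gamma\lambda_{i+1}$ such that the polynomials $p_c(z)=\prod_i(z-c\lambda_i)$ satisfy

$$\gamma^{-m}p_\gamma(z)+z^2p_{1/\gamma}(z)=(z^2-z+1)\,p_1(z),\qquad(1/\gamma-1)\sum_i\lambda_i=1.\tag{14}$$

We use an electrostatic argument in the style of Stieltjes. For $0<\tau\le1$, let $\gamma=e^{-\tau}$ and

$$g_\tau(d)=\ln\frac{\sinh((d+\tau)/2)}{\sinh((d-\tau)/2)},\qquad|d|>\tau.$$

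This function is odd. On $(\tau,\infty)$ it is positive and decreasing, with an integrable singularity at $\tau$. For $r>0$ we have $g_\tau(\tau+r)\le\ln[\sinh(r/2+1)/\sinh(r/2)]$. Hence $\int_\tau^dg_\tau\le C(1+d)$, uniformly in $\tau$.

On the closed convex set $\{\xi\in\mathbb R^m:\xi_{i+1}-\xi_i\ge\tau\text{ for all }i\}$, minimize

$$\mathcal E(\xi)=\sum_i\xi_i^2-\sum_{i>j}\int_\tau^{\xi_i-\xi_j}g_\tau(r)\,dr.$$

This function is continuous, strictly convex, and coercive uniformly in $\tau$. It has a unique minimizer. Comparison with the point $(1,\dots,m)$ shows that the minimizer is bounded uniformly in $\tau$.

The minimizer is interior, because at a boundary point the derivative in the direction $(1,\dots,m)$ is $-\infty$. It therefore satisfies

$$2\xi_i=\sum_{j\ne i}g_\tau(\xi_i-\xi_j).$$

The Hessian of $\mathcal E$ is positive definite, so the minimizer depends continuously on $\tau$ by the implicit function theorem. Summing the equations gives $\sum\xi_i=0$. With $\lambda_i=e^{\xi_i}$ we obtain $\lambda_i<\gamma\lambda_{i+1}$ and

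$$\prod_i\lambda_i=1,\qquad\lambda_i^2=\prod_{j\ne i}\frac{\lambda_i-\gamma\lambda_j}{\gamma\lambda_i-\lambda_j}.$$

The last equations say that

$$Q(z):=\gamma^{-m}p_\gamma(z)+z^2p_{1/\gamma}(z)=\gamma^{-m}\Big[\prod_j(z-\gamma\lambda_j)+z^2\prod_j(\gamma z-\lambda_j)\Big]$$

vanishes at every $\lambda_i$. Comparing the constant term and the two leading coefficients gives

$$Q(z)=(z^2-a(\tau)z+1)\,p_1(z),\qquad a(\tau)=(e^\tau-1)\sum_i\lambda_i.$$

As $\tau\to0$, $a(\tau)\to0$. By the AM–GM inequality, $a(\tau)\ge m(e^\tau-1)$, and this lower bound equals $1$ when $\gamma=1-1/n$. The intermediate value theorem gives a $\gamma\in[1-1/n,1)$ with $a(\tau)=1$. This proves (14).

### Step 2: a self-similar state

Let $E_*=\operatorname{diag}(0,\lambda_1/\gamma,\dots,\lambda_m/\gamma)$. The zeros of $p_1$ strictly interlace the eigenvalues of $E_*$. So $p_1(z)/(zp_{1/\gamma}(z))$ has positive residues summing to one. Their square roots form a unit vector $u_*$ with

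$$u_*^T(z-E_*)^{-1}u_*=\frac{p_1(z)}{z\,p_{1/\gamma}(z)}.$$

Define $P,\alpha,b,C$ for $(E_*,u_*)$ as in Section 4. By (9), $\det(z-C)=p_1(z)$. By (14), $\alpha=\operatorname{tr}E_*-\operatorname{tr}C=1$. Thus $q_*:=E_*u_*=u_*+b$. Using (9) and (14) again,

$$\begin{aligned}q_*^T(z-PE_*P)^{-1}q_*&=\frac1z+z-1-\frac{z\,p_{1/\gamma}(z)}{p_1(z)}\\&=\gamma^{-m}\frac{p_\gamma(z)}{z\,p_1(z)}=\gamma^{-m}\,u_*^T(z-\gamma E_*)^{-1}u_*.\end{aligned}$$

Letting $z\to\infty$ gives $\|q_*\|^2=\gamma^{-m}$. The matrices $PE_*P$ and $\gamma E_*$ have the same simple eigenvalues. The identity shows that $q_*/\|q_*\|$ and $u_*$ have the same squared coordinates in the respective eigenbases. Hence there is an orthogonal matrix $U$ with

$$PE_*P=\gamma\,UE_*U^T,\qquad q_*/\|q_*\|=Uu_*.\tag{15}$$

### Step 3: an exact run

For $f=\frac12\|x\|^2$ we have $\eta_k=0$. The exact iteration is $E_{k+1}=T_{t_k}(E_k,u_k)$, with $u_{k+1}$ the normalization of $(I+E_{k+1})^{-1}E_ku_k$. Substitute

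$$E_k=\varepsilon\gamma^kU^kX_kU^{-k},\qquad u_k=U^kv_k.$$

The iteration becomes $(X_{k+1},v_{k+1})=\Psi(\varepsilon\gamma^k,t_k;X_k,v_k)$, where, with $P_v=I-vv^T$,

$$\Psi(e,t;X,v)=\Big(\gamma^{-1}U^TYU,\ \frac{U^Tw}{\|w\|}\Big),$$

$$Y=P_vXP_v-\frac{et\,P_vXvv^TXP_v}{1+e\,v^TXv},\qquad w=(I+eY)^{-1}Xv.$$

The map $\Psi$ is smooth near $e=0$, $(X,v)=(E_*,u_*)$, uniformly in $t\in[0,1]$. At $e=0$ it is independent of $t$, and it fixes $(E_*,u_*)$ by (15).

We now apply the Lyapunov–Perron method. Choose a chart $\zeta$, centred at this fixed point, for pairs consisting of a symmetric matrix and a unit vector. The recurrence takes the form

$$\zeta_{k+1}=M\zeta_k+R_k(\zeta_k).$$

Here $M$ is a fixed matrix, $\|R_k(0)\|\le C\varepsilon\gamma^k$, and $R_k$ is $C(r+\varepsilon)$-Lipschitz on the ball $\|\zeta\|\le r$ for small $r$.

Choose $\vartheta\in(\gamma,1)$ that is not the modulus of an eigenvalue of $M$. Let $\Pi_<$ and $\Pi_>$ be the spectral projections of $M$ for moduli below and above $\vartheta$. On sequences with norm $\sup_k\vartheta^{-k}\|\zeta_k\|$, define

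$$(\mathcal Gg)_k=\sum_{0\le j<k}M^{k-1-j}\Pi_<g_j-\sum_{j\ge k}M^{k-1-j}\Pi_>g_j,$$

where negative powers act on the range of $\Pi_>$. This operator is bounded, and $(\mathcal Gg)_{k+1}-M(\mathcal Gg)_k=g_k$.

Choose $r$ small and then $\varepsilon>0$ small. The map $\zeta\mapsto\mathcal G\big((R_k(\zeta_k))_k\big)$ is then a contraction of the closed ball of radius $r$ into itself. Its fixed point solves the recurrence and satisfies $(X_k,v_k)\to(E_*,u_*)$.

Take $B_0=I+E_0$ and $x_0=-B_0u_0$. For small $\varepsilon$, all $B_k$ are positive definite, and the method generates exactly these $E_k$ and $u_k$. Since $E_*u_*\ne0$, we have $\rho_k\asymp\varepsilon\gamma^k$.

Because $E_{k+1}u_k=0$, we have $\rho_k\le\Delta_k\le\|E_k\|+\|E_{k+1}\|$. So $\Delta_k\asymp\varepsilon\gamma^k$. By (1), also $\|x_{k+1}\|/\|x_k\|\asymp\varepsilon\gamma^k$. The run is therefore regular, and

$$\ln\|x_k\|=\tfrac12k^2\ln\gamma+O(k).\qquad∎$$

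## 7. What remains open

The counterexample in Theorem 1 is $C^\infty$ but not analytic, so the question for analytic maps is not decided here. For $n\ge3$, the worst-case constant in the BFGS exponent is determined only up to the factor $1/\ln2$. We do not claim that the dependence on $\kappa$ for PSB is sharp.
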